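\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Quest}{Question}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\ch}{\mathrm{ch}}

\begin{document}

\title{Linking numbers and zero in the spectrum of three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov's zero-in-the-spectrum conjecture predicts that the Hodge Laplacian of a uniformly contractible Riemannian manifold is not invertible. We prove it for three-manifolds of bounded geometry. Contractibility turns out to be unnecessary: it suffices that the first integral homology have finite exponent. In particular the conclusion holds for all simply connected three-manifolds of bounded geometry, a statement which is false in high dimensions. We also prove a counterpart for closed manifolds: a rational homology sphere of bounded geometry and large volume, with a uniform spectral gap in all degrees, has first homology of order exponential in the volume. For hyperbolic manifolds no assumption on the injectivity radius is needed. Both results come from studying linking numbers by means of the odd signature operator.
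\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

A basic problem in the spectral geometry of open manifolds is to decide when the Hodge Laplacian $\Delta$, acting on $L^2$ forms of all degrees, can be invertible. The \textit{zero-in-the-spectrum conjecture}, which goes back to Gromov \cite{Gro} and is surveyed by Lott \cite{Lott}, predicts that this never happens for a complete manifold which is \textit{uniformly contractible}, i.e. in which every ball of radius $r$ contracts inside the concentric ball of some radius $R(r)$.

Zero is known to lie in the spectrum for complete surfaces, for hyperspherical manifolds, and for universal covers of closed three-manifolds, see \cite{Lott}. For uniformly contractible manifolds of bounded geometry, Yu proved the conjecture assuming finite asymptotic dimension \cite{Yu1} or, more generally, the existence of a coarse embedding in Hilbert space \cite{Yu2}. On the other hand, Farber and Weinberger \cite{FW} found simply connected manifolds of bounded geometry, in dimension six, for which $\Delta$ is invertible; see also \cite{HRS}. All the positive results above in dimension three use a cocompact group action or a hypothesis on the geometry at large scale. As far as we know, the following question has remained open, even for metrics on $\R^3$.

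\begin{Quest}\label{quest1}
Let $X$ be a complete Riemannian three-manifold of bounded geometry which is uniformly contractible, or only simply connected. Does zero belong to the spectrum of $\Delta$?
\end{Quest}

Throughout the paper, \textit{bounded geometry} means that the sectional curvature is bounded and the injectivity radius is positive. Our first result answers Question \ref{quest1} under a weaker, purely homological, assumption.

\begin{thm}\label{thm1}
Let $X$ be a complete oriented Riemannian three-manifold of bounded geometry. If $N\cdot H_1(X;\ZZ)=0$ for some integer $N\geq1$, then zero belongs to the spectrum of the Hodge Laplacian on $L^2$ forms. In particular, the zero-in-the-spectrum conjecture holds for uniformly contractible three-manifolds of bounded geometry.
\end{thm}

There is a parallel problem for closed manifolds. For a rational homology sphere $Y$, denote by $\lambda_1$ the first positive eigenvalue on functions and by $\lambda_1^*$ the first eigenvalue on coexact $1$-forms; their minimum is the first positive eigenvalue of $\Delta$. Interest in $\lambda_1^*$ was raised by the theorem of Lin and Lipnowski that a hyperbolic $Y$ with $\lambda_1^*>2$ is an $L$-space \cite{LL1}. Abdurrahman, Adve, Giri, Lowe and Zung \cite{AAGLZ} constructed hyperbolic integer homology spheres of unbounded volume with $\lambda_1^*$ bounded below. They also showed that such a gap forces unbounded torsion when the manifolds converge to a tame limit. Explicit families with a gap are studied in \cite{LL3}. Zung \cite{Zung} constructed three-manifolds which are expanders in all dimensions, and proved that expanders (in the sense of filling inequalities for cycles) have a large amount of torsion homology. Since $|H_1(Y;\ZZ)|$ is at most exponential in the volume under bounded geometry, the strongest conclusion one can hope for is the following.

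\begin{Quest}\label{quest2}
Does a uniform spectral gap in all degrees force $|H_1(Y;\ZZ)|$ to be exponential in $\vol(Y)$?
\end{Quest}

Our second result shows that it does, and that the torsion cannot be concentrated in elements of bounded order.

\begin{thm}\label{thm2}
Given $\iota,\lambda>0$ and an integer $N\geq1$, there are $c,V_0>0$ with the following property. If $Y$ is a Riemannian rational homology three-sphere with
\begin{equation*}
|\mathrm{sec}|\leq1,\qquad \inj(Y)\geq\iota,\qquad \lambda_1,\lambda_1^*\geq\lambda,\qquad \vol(Y)\geq V_0,
\end{equation*}
then $|N\cdot H_1(Y;\ZZ)|\geq e^{c\cdot\vol(Y)}$.
\end{thm}

\begin{cor}\label{corhyp}
For hyperbolic rational homology spheres, Theorem \ref{thm2} holds without the assumption on the injectivity radius, and with $c,V_0$ depending only on $\lambda$ and $N$. In particular, only finitely many hyperbolic integer homology spheres satisfy $\lambda_1,\lambda_1^*\geq\lambda$.
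\end{cor}

\begin{remark}
By the examples of \cite{AAGLZ}, the assumption on $\lambda_1$ cannot be dropped. We do not know whether Theorem \ref{thm1} holds without bounded geometry, or for all $X$ with finitely generated first homology. The constants of Theorem \ref{thm2} come from a compactness argument, and we do not estimate them.
\end{remark}

One step in the proof of Theorem \ref{thm2} adapts part of the method by which Lin and Lipnowski \cite{LL2} compute eta and Fr\o yshov invariants of hyperbolic three-manifolds. They work with the first order operator $\ast d$ rather than with its square, and split the function $\sgn(t)$ into two pieces. One is the Fourier transform of an \textit{odd} test function, and is governed by short geodesics. The other is a tail, which is small when there is a spectral gap. Integrality constraints from the linking form then turn the approximation into an exact value. We apply a similar splitting to the odd function $1/t$, and to matrix coefficients in place of the trace. The matrix coefficients of $(\ast d)^{-1}$ are linking numbers, so that a spectral gap makes linking numbers local up to a small error. The proofs are organized around a dichotomy:
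\begin{itemize}
\item if many distant balls contain a pair of short loops whose linking number is far from an integer, then these loops give independent homology classes, and the homology is exponentially large;
\item if all the linking numbers of an open manifold are integers, then the magnetic field of a loop is the differential of a circle-valued function. The spectral gap forces this function to be almost constant away from the loop, and we deduce that the manifold is Gromov hyperbolic.
\end{itemize}
In the second case the large scale geometry, about which we assumed nothing, is now simple enough for index theory to contradict the gap.

Several steps have close relatives in the literature. The use of finite propagation speed goes back to \cite{CGT}, and the weighted estimate in Lemma \ref{weight} to \cite{CT}. The first alternative is modelled on the way homoclinic points produce entropy \cite{LS}. The passage from homological fillings to hyperbolicity is in the spirit of \cite{Ger} and \cite{KK}, and the comparison of rational and integral fillings in three-manifolds is a theme of \cite{Zung}. The last step is a direct version of the index theory of hyperbolic metric spaces \cite{HR}, based on the relative index theorem of \cite{GL}.
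\\
\par
\textit{Note for the reader.} We do not assume that the manifolds are locally symmetric, so the wave equation takes the place of the Selberg trace formula. No familiarity with \cite{LL2} or with coarse index theory is needed.
\\
\par
\textit{Plan of the paper.} Section \ref{background} recalls the odd signature operator and its relation with linking numbers. In Section \ref{odd} we introduce the odd test functions and treat the first alternative. The second alternative occupies Sections \ref{thin} and \ref{flow}, where Theorem \ref{thm1} is proved. Section \ref{torsion} contains the proofs of Theorem \ref{thm2} and Corollary \ref{corhyp}.

\vspace{0.5cm}
\section{Background on the odd signature operator and linking numbers}\label{background}

All manifolds are connected, oriented and complete. We write $B(x,s)$ for an open ball and $U_s(c)$ for the open $s$-neighborhood of a set $c$. Chains are finite and piecewise smooth.

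\subsection{Spectral gaps and bounded geometry}
We say that a three-manifold \textit{has gap} $\lambda>0$ in either of the following cases:
\begin{itemize}
\item it is non-compact, and the spectrum of $\Delta$ on $L^2$ forms lies in $[\lambda,\infty)$;
\item it is a rational homology sphere with $\lambda_1,\lambda_1^*\geq\lambda$.
\end{itemize}
Equivalently, the $L^2$ de Rham complex is exact (apart from the constants and the volume form in the closed case), and every exact form $\theta$ has a primitive of norm at most $\lambda^{-1/2}\|\theta\|$. A bi-Lipschitz change of metric therefore changes the gap by a bounded factor.

A metric with $|\mathrm{sec}|\leq1$ and $\inj\geq\iota$ is uniformly bi-Lipschitz to one for which all derivatives of the curvature are bounded \cite{Shi}, and the injectivity radius of the new metric is bounded below in terms of $\iota$ \cite{CGT}. After rescaling we may, and will, assume that
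\begin{equation}\label{normal}
\inj\geq10,\qquad |\mathrm{sec}|\leq 1/100,\qquad |\nabla^j\mathrm{Rm}|\leq C_j\quad\text{for all }j,
\end{equation}
with $C_j$ depending only on $\iota$. Unless we say otherwise, $C$ denotes a constant depending only on $\iota$, $\lambda$ and $N$.

\subsection{The odd signature operator}
This is the operator on $\Omega^1\oplus\Omega^0$ given by
\begin{equation*}
D(\alpha,g)=(\ast d\alpha+dg,\ d^*\alpha).
\end{equation*}
It is essentially self-adjoint, and $D^2=\Delta$. For a Lipschitz function $w$, the commutator $[D,w]$ has pointwise norm $|dw|$, and the wave group $e^{-isD}$ propagates with unit speed.

Assume from now on that the manifold has gap $\lambda$. Then $\|D^{-1}\|\leq\lambda^{-1/2}$, where in the closed case we invert $D$ on the orthogonal complement of the constants. By Hodge theory:
\begin{itemize}
\item if $\theta$ is a closed $L^2$ one-form, then $D^{-1}\theta$ is an $L^2$ function $g$ with $dg=\theta$;\item if $\omega$ is a closed $L^2$ two-form, then $D^{-1}(\ast\omega)$ is a coclosed $L^2$ one-form $A$ with $dA=\omega$.
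\end{itemize}

\subsection{Linking numbers}
Fix a Thom form for the diagonal of the manifold, supported within distance $1/2$ of the diagonal and bounded by $C$. Integrating it over a $k$-chain $c$ gives a smooth $(3-k)$-form $\omega_c$, compactly supported in $U_1(c)$. We have $d\omega_c=\pm\omega_{\partial c}$, and if $c$ is a cycle then $\omega_c$ represents its Poincar\'e dual in $H^{3-k}_c(U_1(c))$. For a $1$-chain,
\begin{equation}\label{thombound}
|\omega_c(x)|\leq C\cdot\mathrm{length}(c\cap B(x,1)),\qquad \|\omega_c\|\leq C\cdot\mathrm{length}(c).
\end{equation}
To a $1$-cycle $a$ we associate the one-form $A_a=D^{-1}(\ast\omega_a)$, which can be thought of as the magnetic field of a current flowing along $a$. It is closed and coclosed outside $U_1(a)$.

\begin{defn}
Two integral $1$-cycles $a,b$ are \textit{apart} if their distance is greater than $2$. In this case their \textit{linking number} is
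\begin{equation*}
\lk(a,b)=\int_bA_a=\langle D^{-1}(\ast\omega_a),\ast\omega_b\rangle\in\R.
\end{equation*}
\end{defn}

In a rational homology sphere this is the usual linking number, up to a sign convention. We only need the following properties.

\begin{lemma}\label{integral}
The number $\lk(a,b)$ does not change if $\omega_a$ and $\omega_b$ are replaced by other representatives of their classes in $H_c^2(U_1(a))$ and $H^2_c(U_1(b))$. If $a$ vanishes in integral homology, then $\lk(a,b)\in\ZZ$.
\end{lemma}
\begin{proof}
Changing $\omega_a$ by $d\beta$ changes $A_a$ by the sum of $\beta$ and a closed $L^2$ form. The latter is exact, so the period along $b$ is unchanged when $\beta$ is supported in $U_1(a)$. The independence of $\omega_b$ follows because $A_a$ is closed on $U_1(b)$.

If $a=\partial S$ for an integral chain $S$, then $A_a\mp\omega_S$ is closed and in $L^2$, hence exact. So $\lk(a,b)=\pm\int_b\omega_S$, which is up to sign the intersection number of $S$ and $b$.
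\end{proof}

\vspace{0.5cm}
\section{Linking numbers via odd test functions}\label{odd}

\subsection{Splitting the inverse}
We use the convention $\widehat H(t)=\int H(s)e^{-ist}ds$. Fix an even smooth function $H$, supported in $[-1,1]$ and of integral one. For $T>0$ consider the odd test function
\begin{equation*}
K_T(s)=\sgn(s)\int_{|s|/T}^\infty H(x)\,dx,
\end{equation*}
which is supported in $[-T,T]$. Its distributional derivative is $\delta_0-T^{-1}H(s/T)$, and therefore
\begin{equation*}
\frac1t=i\widehat{K_T}(t)+\frac{\widehat H(Tt)}{t}.
\end{equation*}
Applying this identity to $D$, we obtain the following analogue of the splitting of the eta invariant in \cite[Section 4]{LL2}.

\begin{lemma}\label{split}
On a manifold with gap $\lambda$ we have $D^{-1}=G_T+E_T$, where
\begin{equation*}
G_T=i\int_{-T}^TK_T(s)e^{-isD}ds
\end{equation*}
enlarges supports by at most $T$, and $\|E_T\|\leq C/T$.
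\end{lemma}
\begin{proof}
The statement on supports follows from unit propagation speed. For $|t|\geq\sqrt\lambda$ we have $|\widehat H(Tt)/t|\leq\|H'\|_{L^1}/(Tt^2)\leq C/T$, and we conclude by the spectral theorem.
\end{proof}

\subsection{Independent homology classes}
Fix $N\geq1$, and let $Y$ be a rational homology sphere with gap $\lambda$.

\begin{defn}
A point $y\in Y$ is \textit{$k$-linked} if $B(y,k)$ contains two integral $1$-cycles $a,b$ of length at most $k$ which are apart, and for which $N\cdot\lk(a,b)$ has distance at least $1/k$ from $\ZZ$.
\end{defn}

\begin{prop}\label{independent}
For every $k\geq1$ there is $R$, depending only on $k,\iota,\lambda,N$, such that if $Y$ contains $m$ points which are $k$-linked and pairwise at distance at least $R$, then $|N\cdot H_1(Y;\ZZ)|\geq2^m$.
\end{prop}
\begin{proof}
Let $a_i,b_i$ be the cycles near the $i$-th point, and set $\alpha_i=\ast\omega_{a_i}$ and $\beta_i=\ast\omega_{b_i}$. By (\ref{thombound}) these forms have norm at most $L=Ck$. Choose $T$ so large that the bound $\varepsilon$ for $\|E_T\|$ in Lemma \ref{split} satisfies $2\varepsilon L^2<1/(Nk)$, and let $R=T+2k+3$. Forms with different indices have supports at distance more than $T$, hence
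\begin{equation}\label{offdiag}
\lk(a_i,b_j)=\langle E_T\alpha_i,\beta_j\rangle\qquad\text{for }i\neq j.
\end{equation}

We claim that the $2^m$ classes $N\sum_{i\in I}[a_i]$, for $I\subset\{1,\dots,m\}$, are distinct. If not, $N\sum w_ia_i$ is null-homologous for a non-zero vector $w\in\{0,\pm1\}^m$. Let $J$ be the support of $w$, and for $j\in J$ set
\begin{equation*}
e_j=\sum_{i\neq j}w_i\,\lk(a_i,b_j).
\end{equation*}
By Lemma \ref{integral}, $N(w_j\lk(a_j,b_j)+e_j)$ is an integer. Therefore $|e_j|\geq1/(Nk)$ for all $j\in J$.

On the other hand, let $\alpha=\sum w_i\alpha_i$, so that $\|\alpha\|\leq L|J|^{1/2}$. By (\ref{offdiag}),
\begin{equation*}
e_j=\langle E_T\alpha,\beta_j\rangle-w_j\langle E_T\alpha_j,\beta_j\rangle.
\end{equation*}
As the $\beta_j$ are orthogonal, we obtain
\begin{equation*}
\Big(\sum_{j\in J}e_j^2\Big)^{1/2}\leq L\|E_T\alpha\|+\varepsilon L^2|J|^{1/2}\leq2\varepsilon L^2|J|^{1/2}<\frac{|J|^{1/2}}{Nk},
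\end{equation*}
which is a contradiction.
\end{proof}

\begin{remark}
It matters that Lemma \ref{split} bounds an operator norm. The volume of balls may grow much faster than the individual linking numbers decay, so estimating the terms of $e_j$ one at a time would not suffice.
\end{remark}

\subsection{Geometric limits}
Recall that every sequence of pointed manifolds satisfying (\ref{normal}) has a subsequence which converges smoothly to a complete pointed manifold satisfying (\ref{normal}), see \cite{Ham}. This means that there are embeddings $\Phi_n$, of larger and larger neighborhoods of the basepoint of the limit, along which the metrics converge in $C^\infty$ on compact sets. We take them to preserve basepoints and orientations.

\begin{lemma}\label{limit}
Let $Y_n$ be rational homology spheres with gap $\lambda$ and $\vol(Y_n)\to\infty$, and suppose that $(Y_n,y_n)$ converges smoothly to $(X,o)$. Then $X$ is non-compact and has gap $\lambda$. If $a,b$ are cycles in $X$ which are apart, then
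\begin{equation*}
\lk_{Y_n}(\Phi_na,\Phi_nb)\longrightarrow\lk_X(a,b).
\end{equation*}
\end{lemma}
\begin{proof}
The diameters of the $Y_n$ tend to infinity, so $X$ is non-compact. Let $u$ be a smooth compactly supported section of $\Omega^1\oplus\Omega^0$ on $X$. When we transplant $u$ to $Y_n$, its projection onto the constants has norm $O(\vol(Y_n)^{-1/2})$. Passing to the limit we get $\|Du\|^2\geq\lambda\|u\|^2$. Thus $\Delta\geq\lambda$ in degrees $0$ and $1$, and in all degrees by Hodge duality.

By Lemma \ref{integral}, for large $n$ we can compute the linking number in $Y_n$ by transplanting $\omega_a$ and $\omega_b$. In $X$ and in each $Y_n$, it differs from $\langle G_T(\ast\omega_a),\ast\omega_b\rangle$ by $O(1/T)$, uniformly in $n$. The latter quantity is obtained by solving the wave equation for time at most $T$. It therefore depends only on the metric in a fixed compact set, and it does so continuously in the $C^\infty$ topology. We conclude by letting first $n$ and then $T$ tend to infinity.
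\end{proof}

\vspace{0.5cm}
\section{Integral linking numbers and thin triangles}\label{thin}

In this section and the next we prove the following result, which is the core of the paper.

\begin{thm}\label{core}
Let $X$ be a non-compact three-manifold of bounded geometry with gap $\lambda>0$. For every $N\geq1$ there are two integral $1$-cycles $a,b$ in $X$ which are apart and satisfy $N\cdot\lk(a,b)\notin\ZZ$.
\end{thm}

We argue by contradiction, and so make the following standing assumption until the end of Section \ref{flow}.
\\
\par
\textbf{Assumption.} The manifold $X$ is non-compact, satisfies (\ref{normal}) and has gap $\lambda$. All its linking numbers belong to $\frac1N\ZZ$.

\subsection{Weighted estimates}
Set $\kappa=\sqrt\lambda/2$, and for $x\in X$ let $w_x=e^{-\kappa d(x,\cdot)}$.

\begin{lemma}\label{weight}
For all $x\in X$ and $v\in L^2$ we have $\|w_xD^{-1}v\|\leq\kappa^{-1}\|w_xv\|$.
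\end{lemma}
\begin{proof}
Let $u=D^{-1}v$. The function $w_x$ is bounded and $|dw_x|\leq\kappa w_x$, so $w_xu$ lies in the domain of $D$ and
\begin{equation*}
2\kappa\|w_xu\|\leq\|D(w_xu)\|\leq\|w_xv\|+\kappa\|w_xu\|.\qedhere
\end{equation*}
\end{proof}

\subsection{Filling cycles}
By a \textit{geodesic triangle} we mean a loop formed by three minimizing geodesic segments. The next proposition is the only place where we use the integrality of linking numbers.

\begin{prop}\label{fill1}
There is $R_0$ such that every geodesic triangle $c$ in $X$ vanishes in $H_1(U_{R_0}(c);\R)$.
\end{prop}
\begin{proof}
Write $A=A_c$, and let $\mathbf{1}$ be the indicator function of $U_3(c)$. Fix $x\in X$, and let $r=d(x,c)$. The set $U_3(c)$ is covered by balls of radius $4$ whose centers are spaced at unit distance along the sides of $c$. As the sides are minimizing, at most $6s+6$ of the centers lie in $B(x,s)$, and none does if $s\leq r$. Hence
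\begin{equation*}
\|w_x\mathbf{1}\|\leq Ce^{-\kappa r/2}.
\end{equation*}
By (\ref{thombound}) we have $|\omega_c|\leq C\cdot\mathbf{1}$, so Lemma \ref{weight} gives
\begin{equation}\label{decayA}
\|w_xA\|\leq Ce^{-\kappa r/2}.
\end{equation}

On the open set $\{d(\cdot,c)>2\}$ the form $NA$ is closed, and by our assumption its periods are integers. So there is a function $\psi$ on this set, with values in the unit circle of $\C$, such that
\begin{equation*}
d\psi=2\pi iN\psi A.
\end{equation*}
Let $\chi$ be a smooth cutoff which vanishes on $U_{5/2}(c)$, equals $1$ outside $U_3(c)$, and satisfies $0\leq\chi\leq1$ and $|d\chi|\leq3$. The function $\chi\psi$ is defined on all of $X$, and
\begin{equation*}
|d(\chi\psi)|\leq2\pi N|A|+3\cdot\mathbf{1}.
\end{equation*}
Thus $d(\chi\psi)$ is a closed $L^2$ one-form, and $g=D^{-1}d(\chi\psi)$ is an $L^2$ function with the same differential. We get
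\begin{equation*}
\chi\psi=z_0+g
\end{equation*}
for a constant $z_0\in\C$. A second application of Lemma \ref{weight} gives
\begin{equation}\label{decayg}
\|w_xg\|\leq Ce^{-\kappa r/2}.
\end{equation}

Suppose now that $r\geq5$. The form $A$ is harmonic on $B(x,2)$, so (\ref{decayA}) and elliptic regularity show that $|dg|=2\pi N|A|\leq Ce^{-\kappa r/2}$ on $B(x,1)$. Together with (\ref{decayg}) this yields the pointwise bound
\begin{equation*}
|\psi(x)-z_0|=|g(x)|\leq Ce^{-\kappa r/2}.
\end{equation*}
As $X$ is non-compact, $r$ can be arbitrarily large, and so $|z_0|=1$. Choose $R_0\geq7$, independently of $c$, such that the right hand side is less than $1$ whenever $r>R_0-2$. On the set $\{d(\cdot,c)>R_0-2\}$ the principal branch of the logarithm then defines a function
\begin{equation*}
h=\frac{1}{2\pi iN}\log(\psi/z_0),\qquad dh=A.
\end{equation*}
Let $\chi'$ be a smooth cutoff which vanishes on $U_{R_0-3/2}(c)$ and equals $1$ outside $U_{R_0-1}(c)$. Then $A-d(\chi'h)$ is a primitive of $\omega_c$ with compact support in $U_{R_0}(c)$. The claim follows from Poincar\'e duality for this open set.
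\end{proof}

The corresponding statement for $2$-cycles uses only the gap.

\begin{lemma}\label{fill2}
For every $s$ there is $s'$ such that every real $2$-cycle in a ball $B(x,s)$ is a boundary in $B(x,s')$.
\end{lemma}
\begin{proof}
If $z$ is such a cycle, then $\omega_z=dg$ for an $L^2$ function $g$, which is locally constant outside the closed ball $\overline B(x,s+1)$. Let $\Omega$ be a component of the complement of this ball on which $g\neq0$; it has finite volume. Consider the function equal to $\min\{1,d(x,\cdot)-s-1\}$ on $\Omega$ and to zero elsewhere. The gap on functions gives
\begin{equation*}
\lambda\cdot\vol(\Omega\setminus B(x,s+2))\leq\vol\,B(x,s+2).
\end{equation*}
A minimizing geodesic from a point of $\Omega$ to $x$ stays in $\Omega$ until it reaches $\overline B(x,s+1)$, and unit balls have volume bounded below. It follows that $\Omega\subset B(x,s'-1)$, with $s'$ depending only on $s,\iota,\lambda$. Hence $g$ has compact support in $B(x,s')$, and we conclude by Poincar\'e duality.
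\end{proof}

\subsection{Hyperbolicity}

\begin{cor}\label{hyperbolic}
Each side of a geodesic triangle in $X$ lies within distance $3R_0+2$ of the union of the other two. That is, $X$ is Gromov hyperbolic.
\end{cor}
\begin{proof}
Let $[u,v]$ be a side of the triangle $c$, and let $c'$ be the union of the other two. Suppose that $x\in[u,v]$ has distance more than $3R_0+2$ from $c'$. Set $\rho=d(u,\cdot)-d(u,x)$, and let $\theta:\R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$.

A point $y\in U_{R_0}([u,v])$ with $|\rho(y)|<1$ satisfies $d(x,y)<2R_0+1$, so it does not belong to $U_{R_0}(c')$. We therefore obtain a continuous map $U_{R_0}(c)\to\R/\ZZ$ by taking $\theta\circ\rho$ on $U_{R_0}([u,v])$ and $0$ on $U_{R_0}(c')$. This map has degree $\pm1$ on $c$, contradicting Proposition \ref{fill1}.
\end{proof}

\vspace{0.5cm}
\section{Spectral flow and zero in the spectrum}\label{flow}

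We keep the assumption of Section \ref{thin}. Our goal is to construct a line bundle far out in $X$ which varies arbitrarily slowly and has non-zero degree on a large surface. Twisting by it will force an eigenvalue through the gap.

\subsection{The sphere at a large radius}
Fix $o\in X$, and write $|x|=d(o,x)$. For a radius $r$ to be chosen below, let $V$ be a finite subset of the sphere $\{|x|=r\}$ such that every point of the sphere is within distance $1$ of $V$. Define a (discontinuous) map $\pi:X\to X$ as follows. If $|x|\leq r$, let $\pi(x)=x$. Otherwise choose a minimizing geodesic from $o$ to $x$, and let $\pi(x)\in V$ be within distance $1$ of the point where it crosses the sphere.

In a hyperbolic space, minimizing geodesics from $o$ to $x$ and to $y$ stay uniformly close up to time $(|x|+|y|-d(x,y))/2$, see \cite[III.H.1.17]{BH}. By Corollary \ref{hyperbolic} there is thus a constant $\delta$, \textit{independent of $r$}, such that
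\begin{equation}\label{contract}
d(\pi x,\pi y)\leq\delta\quad\text{whenever }|x|,|y|>r\text{ and }d(x,y)\leq|x|+|y|-2r.
\end{equation}
After enlarging $\delta$, the same conclusion holds whenever $d(x,y)\leq1$. Indeed, if (\ref{contract}) does not apply to such a pair, then $\pi$ moves each of the two points by at most $5/2$.

Let $L$ be the finite simplicial complex with vertex set $V$ whose simplices are the subsets of diameter at most $\delta$. We realize $L$ inside $\R^V$, and compute its homology with chains of ordered tuples of vertices.

Let $W\subset X$ be a compact domain with smooth boundary which contains $B(o,r+2)$. Triangulate it by simplices of diameter less than $1$, and order the vertices. The fundamental chain of $W$ can then be regarded as a chain $[W]$ of ordered tuples of points of $X$, and $\pi_\#\partial[W]$ is a $2$-cycle of $L$.

\begin{lemma}\label{essential}
If $r$ is large enough, then for all such $W$ the cycle $\pi_\#\partial[W]$ is non-zero in $H_2(L;\R)$.
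\end{lemma}
\begin{proof}
We assign to each tuple $(x_0,\dots,x_j)$ in $X$ of diameter at most $\delta$, with $j\leq3$, a real singular chain $F(x_0,\dots,x_j)$, in such a way that $\partial F=F\partial$. For tuples of diameter at most $1$ we take the geodesic simplex, defined by iterated coning; this makes sense by (\ref{normal}). For the remaining pairs we take a minimizing geodesic. For the remaining triples and quadruples we use Proposition \ref{fill1} and Lemma \ref{fill2} respectively. All these chains can be chosen inside $B(x_0,\rho)$, for a constant $\rho$ independent of $r$. We fix $r>\rho+\delta+1$.

Suppose that $\pi_\#\partial[W]=\partial z$ for a chain $z$ of $L$. Then
\begin{equation*}
Z=F(\pi_\#[W]-z)
\end{equation*}
is a singular $3$-cycle in $X$. Since $X$ is non-compact we have $H_3(X;\R)=0$, so $Z$ vanishes in $H_3(X,X\setminus\{o\};\R)$.

By the choice of $r$, a tuple of diameter at most $\delta$ having a vertex with $|x|\geq r$ is sent by $F$ to a chain which misses $o$. On the other tuples of $[W]$ the map $\pi$ is the identity. Hence $Z$ and $F[W]$ have the same class in $H_3(X,X\setminus\{o\};\R)$. But $F[W]$ is the geodesic straightening of the triangulation, so this class is the local orientation. This is a contradiction.
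\end{proof}

From now on $r$, and with it $L$, is fixed. In the rest of this section the constants $C$ may depend on $L$, but not on the parameter $T$.

\subsection{Slowly varying line bundles}

\begin{prop}\label{slow}
There is an integer $n$ with the following property. Let $T>r+2$, and let $W\supset B(o,4T)$ be a compact domain with smooth boundary. Then there is a smooth map $P$ from $\{|x|>3T\}$ to the rank one orthogonal projections of $\C^n$ such that
\begin{equation*}
|dP|\leq C/T,\qquad\langle c_1(P),[\partial W]\rangle\neq0.
\end{equation*}
\end{prop}
\begin{proof}
For $v\in V$ let $X_v=\{y:|y|>r,\ \pi(y)=v\}$. On the set $\{|x|>3T\}$ define
\begin{equation*}
g_v(x)=\max\{0,\,1-d(x,X_v)/T\},\qquad m(x)=\frac{\sum_vg_v(x)\,v}{\sum_vg_v(x)}\in\R^V,
\end{equation*}
with $g_v=0$ if $X_v$ is empty. As $g_{\pi(x)}(x)=1$, the map $m$ is $C/T$-Lipschitz.

Any two points $y,y'\in B(x,T+1)$ satisfy $|y|,|y'|>2T-1>r+T+1$ and $d(y,y')<2T+2$. By (\ref{contract}), the set $\pi(B(x,T+1))$ is therefore a simplex of $L$. It follows that $m$ takes values in $L$. Moreover, if $\sigma$ is a simplex of $\partial W$ containing $x$, then this simplex of $L$ contains both $m(\sigma)$ and the images under $\pi$ of the vertices of $\sigma$. So $m|_{\partial W}$ is homotopic to the simplicial map defined by $\pi$, and Lemma \ref{essential} gives
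\begin{equation*}
m_*[\partial W]\neq0\quad\text{in }H_2(L;\R).
\end{equation*}

Choose once and for all finitely many line bundles on $L$ whose Chern classes span $H^2(L;\R)$. Represent them by smooth rank one projections of $\C^n$, defined and with bounded derivative on a neighborhood of $L$ in $\R^V$. One of them, say $p$, has non-zero degree on $m_*[\partial W]$. We take $P=p\circ\tilde m$, where $\tilde m$ is a smooth uniform approximation of $m$ with $|d\tilde m|\leq C/T$.
\end{proof}

\subsection{Proof of Theorem \ref{core}}
We use the relative index theorem of Gromov and Lawson \cite{GL} in the following form, see \cite{BB}. \textit{Suppose that two Dirac type operators on a complete manifold agree outside a compact set, and are bounded below on sections supported outside a compact set. Then they are Fredholm, and the difference of their indices is the integral of the difference of their Atiyah--Singer densities.}

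Let $T$ be large. Choose a smooth function $\varphi$ on $X$ with
\begin{equation*}
\big|\varphi-|x|/T\big|<1/10,\qquad|d\varphi|\leq2/T,
\end{equation*}
and a regular value $t\in(5,6)$ of $\varphi$. Let $P$ be given by Proposition \ref{slow} for the domain $W=\{\varphi\leq t\}$. Fix a smooth map $\beta$ of degree one from $\R^2$ to the rank one projections of $\C^2$, equal to a constant $\beta_\infty$ outside the disc of radius $1/2$. On $X\times\R$, with coordinates $(x,s)$, define a projection of $\C^2\otimes\C^n$ by
\begin{equation*}
q(x,s)=\beta\big(\varphi(x)-t,\,s/T\big)\otimes P(x)+\beta_\infty\otimes(1-P(x))
\end{equation*}
where $|\varphi-t|<1$, and by $q=\beta_\infty\otimes1$ elsewhere. It is smooth, constant outside a compact set, and satisfies $|dq|\leq C/T$.

Let $\mathcal E$ be the image of $q$, a bundle of rank $n$, with the connection induced from the trivial one. The compactly supported class $\ch(\mathcal E)-n$ is the product of $\ch(P)$ with the pullback of the generator of $H^2_c(\R^2)$ under $(\varphi-t,s/T)$. This pullback is Poincar\'e dual to $\pm\,\partial W\times\{0\}$, hence
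\begin{equation}\label{chern}
\int_{X\times\R}\ch_2(\mathcal E)=\pm\langle c_1(P),[\partial W]\rangle\neq0.
\end{equation}

Let $\mathcal D=d+d^*$ be the signature operator of $X\times\R$. Its square is the Hodge Laplacian of the product, which is at least $\lambda$. The operator twisted by $\mathcal E$ is the compression $q\mathcal Dq$, and for a section $u=qu$ we have
\begin{equation*}
\|q\mathcal Du\|\geq\|\mathcal Du\|-\|[\mathcal D,q]u\|\geq(\sqrt\lambda-C/T)\|u\|.
\end{equation*}
For large $T$ this self-adjoint operator is thus invertible, and so is $\mathcal D$ twisted by the trivial bundle $\C^n$. Both have index zero, and they agree outside a compact set. By the relative index theorem, however, their indices differ by $\pm4\int\ch_2(\mathcal E)$. This contradicts (\ref{chern}) and completes the proof. \qed

\begin{remark}
The index in this argument is the spectral flow of a family of twists of the odd signature operator of $X$, parametrized by $s$. In the language of \cite{LL2}, it counts the jumps of the eta invariant along the family.
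\end{remark}

\subsection{Proof of Theorem \ref{thm1}}
If $X$ is compact, the constants lie in the kernel of $\Delta$. Suppose that $X$ is non-compact and that zero is not in the spectrum, so that $X$ has some gap $\lambda>0$. For every integral $1$-cycle $a$, the cycle $Na$ is null-homologous. By Lemma \ref{integral}, all linking numbers then belong to $\frac1N\ZZ$, which contradicts Theorem \ref{core}. Finally, a uniformly contractible manifold is contractible, hence orientable and with trivial first homology. \qed

\vspace{0.5cm}
\section{Exponential lower bounds for torsion}\label{torsion}

\subsection{Linked points are everywhere}
Theorem \ref{core} has the following consequence for closed manifolds. It says that torsion is visible in every ball of a fixed radius.

\begin{prop}\label{everywhere}
There are $k$ and $V_0$, depending only on $\iota,\lambda,N$, such that in a rational homology sphere satisfying (\ref{normal}), with gap $\lambda$ and volume at least $V_0$, every point is $k$-linked.
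\end{prop}
\begin{proof}
Otherwise there are such manifolds $Y_n$, with $\vol(Y_n)\geq n$, and points $y_n\in Y_n$ which are not $n$-linked. A subsequence of $(Y_n,y_n)$ converges smoothly to a limit $(X,o)$, which is non-compact and has gap $\lambda$ by Lemma \ref{limit}.

Let $a,b$ be integral cycles in $X$ which are apart. For large $n$, the cycles $\Phi_na$ and $\Phi_nb$ are apart, lie in $B(y_n,n)$ and have length at most $n$. Hence $N\cdot\lk(\Phi_na,\Phi_nb)$ is within $1/n$ of an integer. By Lemma \ref{limit} we get $N\cdot\lk(a,b)\in\ZZ$ for all such $a,b$, contradicting Theorem \ref{core}.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
We may assume (\ref{normal}), as this changes the volume and the gap by bounded factors. Let $k$ and $V_0$ be as in Proposition \ref{everywhere}, and let $R$ be as in Proposition \ref{independent}. Choose a maximal set of points of $Y$ which are pairwise at distance at least $R$, and let $m$ be its cardinality. The balls of radius $R$ around these points cover $Y$, and each has volume at most a constant $v$ depending only on $R$. Therefore $m\geq\vol(Y)/v$. All the points are $k$-linked, so
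\begin{equation*}
|N\cdot H_1(Y;\ZZ)|\geq2^m\geq2^{\vol(Y)/v}.
\end{equation*}
This proves the theorem with $c=(\log2)/v$, up to the bounded factor above. \qed

\subsection{Proof of Corollary \ref{corhyp}}
It suffices to show that, for a hyperbolic rational homology sphere, a lower bound on $\lambda_1^*$ implies one on the injectivity radius. Suppose that a closed geodesic has an embedded tube of radius $R>2$. In Fermi coordinates the metric of the tube is
\begin{equation*}
dr^2+\sinh^2(r)\,d\theta^2+\cosh^2(r)\,dz^2.
\end{equation*}
For a smooth function $f$ supported in $[1,R]$, the form $\alpha=f(r)\,dz$ extends by zero to a coclosed form on $Y$. It is coexact because $b_1(Y)=0$. Hence
\begin{equation*}
\lambda_1^*\leq\frac{\|d\alpha\|^2}{\|\alpha\|^2}=\frac{\int f'(r)^2\tanh(r)\,dr}{\int f(r)^2\tanh(r)\,dr},
\end{equation*}
and taking the infimum over $f$ we get $\lambda_1^*\leq\coth(1)\,\pi^2/(R-1)^2$. The radius of the tube around a closed geodesic tends to infinity as the length of the geodesic tends to zero \cite{Mey}. So $\lambda_1^*\geq\lambda$ implies $\inj(Y)\geq\iota(\lambda)$, and Theorem \ref{thm2} applies.

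In particular, a hyperbolic integer homology sphere with $\lambda_1,\lambda_1^*\geq\lambda$ has volume less than $V_0$ and injectivity radius at least $\iota(\lambda)$. There are only finitely many such manifolds. \qed

\vspace{0.5cm}
\end{document}
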